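\documentclass{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}

\newtheorem{dfn}{Definition}[section]
\newtheorem{thm}[dfn]{Theorem}
\newtheorem{lem}[dfn]{Lemma}
\newtheorem{cor}[dfn]{Corollary}
\newtheorem{claim}{Claim}[dfn]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Lam}{\mathbf{\Lambda}}
\newcommand{\Gadm}{G_{\mathrm{adm}}}
\newcommand{\Win}{\mathrm{Win}}
\newcommand{\AD}{\mathsf{AD}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cat}{{}^{\frown}}
\newcommand{\uh}{\mathbin{\upharpoonright}}
\DeclareMathOperator{\crit}{crit}
\DeclareMathOperator{\lh}{lh}
\DeclareMathOperator{\ult}{Ult}
\DeclareMathOperator{\hgt}{ht}

\title{The strength of games ending at the first admissible}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a converse to Neeman's determinacy theorem for games that end at the first ordinal admissible relative to the play. If these games are determined for all projective payoffs, then for every $n$ there is an iterable active premouse with a limit of Woodin cardinals $\kappa$ such that $o(\kappa)=\kappa^{++}$, and with $n$ Woodin cardinals above $\kappa$. Together with Neeman's work this gives an equivalence.
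\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Determinacy hypotheses and mouse existence hypotheses are expected to come in equivalent pairs. The basic example is projective determinacy, which holds exactly when $M_n^\sharp(x)$ exists for all $n$ and all reals $x$ (see \cite{MSW20}). Longer games call for larger mice. Neeman obtained determinacy from mice for games of fixed countable length, and then for four families of games whose length depends on the play: games ending at the first admissible \cite{Ne06}, games of continuously coded length and games ending at a locally uncountable ordinal \cite{Ne04}, and open games of length $\omega_1$ \cite{Ne07}.

Much less is known in the other direction. Lower bounds for games of fixed countable length are due to Trang and Woodin \cite{Tr13} and to Aguilera and M\"uller \cite{AM20}. The first equivalence for games of variable length is recent. It concerns \emph{diagonal games}, which consist of at most $\omega$ blocks, each block fixing the length of the next.

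\begin{thm}[Gappo--M\"uller \cite{GM26}]\label{GM}
The diagonal games with ${<}\omega^2$-$\mathbf{\Pi}^1_1$ payoff are determined if and only if there is an $\omega_1$-iterable active premouse with a cardinal $\lambda$ such that the Woodin cardinals below $\lambda$ have order type $\lambda$.
\end{thm}

Gappo and M\"uller leave open whether any of Neeman's theorems on games of variable length can be reversed. We reverse the first of them. The large cardinals involved lie well beyond those of Theorem~\ref{GM}, since a single measurable limit of Woodin cardinals is already a limit of such $\lambda$.

Let $\R=\omega^\omega$ and $C\subseteq\R^{<\omega_1}$. In round $\xi$ of the game $\Gadm(C)$, the two players alternate natural numbers to produce a real $y_\xi$. The game ends at the first $\alpha>\omega$ such that $L_\alpha[\langle y_\xi\mid\xi<\alpha\rangle]$ is admissible, and Player I wins if $\langle y_\xi\mid \xi<\alpha\rangle\in C$. We call a relation on hereditarily countable sets \emph{projective} if it is definable over $(\mathrm{HC},\in)$ from parameters. This is the same as being projective in the codes.

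We use ``$o(\kappa)=\kappa^{++}$'' to mean that every subset of $\wp(\kappa)$ belongs to the ultrapower by some normal measure on $\kappa$. Under $\mathsf{GCH}$ this implies that $\kappa$ has Mitchell order $\kappa^{++}$. Let $\Phi_n$ be the statement
\begin{quote}
there is a limit of Woodin cardinals $\kappa$ with $o(\kappa)=\kappa^{++}$, and there are $n$ Woodin cardinals above $\kappa$.
\end{quote}
A premouse $M$ is \emph{$n$-large} if it is active and $M|\mu\models\Phi_n$, where $\mu$ is the critical point of its top extender. A countable premouse is \emph{iterable} if it has an iteration strategy for countable stacks of countable normal trees.

\begin{thm}[Neeman \cite{Ne06}]\label{Neeman}
Suppose that for every $n<\omega$ and $x\in\R$ there is an iterable $n$-large $x$-premouse. Then $\Gadm(C)$ is determined for every projective $C$.
\end{thm}

Neeman reduces $\Gadm$ to an iteration game on a model with such a $\kappa$. Theorem~\ref{Neeman} is the form his result takes when Woodin cardinals above $\kappa$ are used, as usual, to absorb the real quantifiers in the payoff. We do not reprove it, and we use it only for Corollary~\ref{equiv}. Our main theorem is its converse.

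\begin{thm}\label{main}
Assume $\mathsf{ZFC}$, and suppose that $\Gadm(C)$ is determined for every projective $C$. Then for every $n<\omega$ and $x\in\R$ there is an iterable $n$-large $x$-premouse.
\end{thm}

\begin{cor}\label{equiv}
The following are equivalent over $\mathsf{ZFC}$:
\begin{enumerate}
\item $\Gadm(C)$ is determined for every projective $C$.
\item For every $n<\omega$ and $x\in\R$ there is an iterable active $x$-premouse with a limit of Woodin cardinals $\kappa$ such that $o(\kappa)=\kappa^{++}$, and with $n$ Woodin cardinals above $\kappa$.
\end{enumerate}
\end{cor}

The proof of Theorem~\ref{GM} passes through a generalized derived model of the mouse. Our proof needs no such model. Let $\Lam$ be the class of sets defined by projective games that are no longer than $\Gadm$. In Sections~\ref{sec:suslin} and~\ref{sec:ad} we show that every set in $\Lam$ is Suslin and co-Suslin in a model of $\AD^+$. In Section~\ref{sec:length} we show that, below an $n$-large mouse, a game of this length can tell an iterable Q-structure from all its rivals. In Section~\ref{sec:mouse} we run a background construction in a coarse mouse that captures this game. If the construction never became $n$-large, it would have too many Woodin cardinals.

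Each of these steps builds on earlier ideas. Section~\ref{sec:suslin} follows the method by which Martin \cite{Ma08} and Steel \cite{St88,St08a} propagate scales through long game quantifiers. The additional requirement here is that the auxiliary games must themselves end by the first admissible. Section~\ref{sec:ad} uses the game of Martin and Steel \cite{MS08}. The connection between admissibility and $o(\kappa)=\kappa^{++}$ is not ours. It appears in \cite{Ne06}, where the hypotheses are described as optimal, and measuring mice by the lengths of iteration games goes back to Steel \cite{St93}. Section~\ref{sec:length} is a self-contained version of that kind of analysis. The reflection argument in Section~\ref{sec:mouse} is the one that Woodin and Steel use with $\Gamma$-Woodin cardinals \cite{St08b,St16}.

Corollary~\ref{equiv} matches the two hierarchies as wholes, and not level by level. In particular, we do not know whether determinacy of $\Gadm$ for ${<}\omega^2$-$\mathbf{\Pi}^1_1$ payoffs alone yields an iterable $0$-large premouse.

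\section{Short games}\label{sec:short}

Throughout Sections~\ref{sec:short}--\ref{sec:ad} we assume that $\Gadm(C)$ is determined for every projective $C$.

Let $z\in\R$, and let $p\in\R^{<\omega_1}$ have length $\alpha$. We call $(z,p)$ \emph{admissible} if $\alpha>\omega$ is a limit ordinal and $L_\alpha[z,p]$ is admissible with respect to predicates for $z$ and $p$. In that case $(z',p')$ is also admissible whenever $z'\in L_\alpha[z,p]$ and $p'$ is a sequence of length $\alpha$ that is $\Delta_1$ over $L_\alpha[z,p]$. Every $\omega_1$-sequence of reals has an initial segment $p$ with $(z,p)$ admissible.

\begin{dfn}
Consider games in which I plays reals at even stages and II plays reals at odd stages. A \emph{projective family} $\langle G_z\mid z\in\R\rangle$ of such games is given by two projective relations, ``$p$ is terminal in $G_z$'' and ``$p$ is won by I in $G_z$.'' A run ends at its first terminal position. The family is \emph{short} if, whenever $(z,p)$ is admissible, some initial segment of $p$, possibly $p$ itself, is terminal in $G_z$.

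We let $\Lam$ be the class of all sets $\{z\mid \text{I has a winning strategy in }G_z\}$, where $\langle G_z\mid z\in\R\rangle$ is a short projective family.
\end{dfn}

We freely insert dummy moves, restrict moves to integers, and impose projective rules. The first player to break a rule loses at once.

\begin{lem}\label{closure}\leavevmode
\begin{enumerate}
\item Every game in a short projective family is determined.
\item $\Lam$ contains the projective sets. It is closed under complements, finite unions, preimages by projective functions, real quantifiers, and the quantifier $\Game^{\R}$ for games of length $\omega$ on $\R$.
\item Games of length $\omega$ on $\R$ with payoff in $\Lam$ are determined.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), require I to play $z$ in round $0$ of $\Gadm$. Read the $\xi$-th move of $G_z$ off the digits that the appropriate player contributes to round $1+\xi$. When $\Gadm$ ends, the resulting position $p$ makes $(z,p)$ admissible, so $G_z$ has been decided. Let $C$ consist of the runs in which I has played $z$ and has won $G_z$. A winning strategy in $\Gadm(C)$ gives one for the same player in $G_z$, by filling in zeros for the opponent's unused digits.

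By (1), exchanging the roles of the players gives closure under complements. Next, suppose that at most $\omega$ moves are put in front of a short game whose parameter is computed recursively from $z$ and these moves. The resulting family is still short. This gives the rest of (2), and (3) follows by applying (1) to the combined game.
\end{proof}

In particular, projective determinacy holds, so every projective set has a projective scale. We next attach natural numbers to the stages of a short game.

\begin{lem}\label{labels}
There is a projective function $\ell(z,p)\in\omega$, defined whenever $(z,p\uh\xi)$ is inadmissible for all $\xi\le\lh(p)$, such that $\ell(z,p\uh\xi)\neq\ell(z,p)$ for all $\xi<\lh(p)$.
\end{lem}

\begin{proof}
We use recursion on $\alpha=\lh(p)$. Let $\ell(z,p)$ code $\langle0\rangle$ if $\alpha=0$, $\langle 1,\ell(z,p\uh\beta)\rangle$ if $\alpha=\beta+1$, and $\langle 2\rangle$ if $\alpha=\omega$.

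If $\alpha>\omega$ is a limit, then $\Delta_0$ collection fails in $L_\alpha[z,p]$. So there are a $\Delta_0$ formula $\varphi$ and sets $a,c$ such that $\alpha$ is the least limit ordinal with $a,c\in L_\alpha[z,p]$ and
\[
L_\alpha[z,p]\models\forall u\in a\,\exists v\,\varphi(u,v,c).
\]
The sets $a,c$ are named in the constructible hierarchy by finitely many formulas and finitely many ordinals $\xi_1,\dots,\xi_m<\alpha$. Let $\ell(z,p)$ be the least number that codes $3$, together with $\varphi$, these formulas and the numbers $\ell(z,p\uh\xi_i)$, for some such choice. Along a given sequence these data determine $\alpha$. Injectivity follows by induction.
\end{proof}

Given a short family $\langle G_z\rangle$, we define its \emph{labelled form} $\langle G^*_z\rangle$. At each step of $G_z^*$, Player I plays a \emph{label} $n\geq1$, and then II plays an \emph{answer} $b\in\omega$. Each move of $G_z$ is spread over $\omega$ steps. If the position reached in $G_z$ is $r$, then the $i$-th label of the next block must be $1+\langle\ell(z,r),i,a\rangle$ for some $a\in\omega$. The $i$-th digit of the next real is $a$ if it is I's turn in $G_z$, and is II's answer otherwise. Terminal positions and their winners are as in $G_z$. This family is short, the same player wins $G_z$ and $G_z^*$, and no label occurs twice in a run.

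A \emph{board} is a legal position of some $G^*_z$, together with $z$. It is \emph{odd} if II is about to answer, and then $n(p)$ denotes its last label. All other boards, including the terminal ones, are \emph{even}. Let $\Win$ be the set of boards from which I has a winning strategy. By Lemma~\ref{closure}, II has a winning strategy from every other board.

\section{Suslin representations from long game determinacy}\label{sec:suslin}

This section is devoted to the following theorem.

\begin{thm}\label{suslin}
For every $A\in\Lam$ there is $B\in\Lam$ such that $A$ is Suslin in $L(B,\R)$.
\end{thm}

Fix a short family defining $A$, and pass to its labelled form. For a wellordered sequence $p$ of distinct labels with answers, let $c(p)$ be the set of all $(m,n,b)$ such that $m$ and $n$ are labels of $p$, $m$ is played no later than $n$, and $n$ is answered by $b$. Then $c(p)$ determines $p$. The set
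\[
Y=\{(z,c(p))\mid p\text{ is a terminal position of $G_z^*$ won by I}\}
\]
has a projective scale $\langle\theta_i\mid i<\omega\rangle$. For a terminal board $p\in\Win$ with parameter $z$, put
\[
\psi_k(p)=\langle \theta_i(z,c(p)),\,t_i(p),\,b_i(p)\mid i\le k\rangle .
\]
Here $t_i(p)=1+\xi$ if the label $i$ is played at step $\xi$, and $b_i(p)$ is its answer. Both are $0$ if $i$ is not played. All tuples are compared lexicographically.

\subsection{Comparing two boards}

\begin{dfn}\label{H}
Let $k<\omega$, and let $p,q$ be boards of the same parity. In the game $H_k(p,q)$, two players F and S extend both boards. S takes the part of I on $p$ and the part of II on $q$, and F takes the other two parts. We keep writing $p,q$ for the current boards.
\begin{enumerate}
\item Suppose the boards are even. If one of them is terminal, the game \emph{stops}. Otherwise F plays a label on $q$, and then S plays a label on $p$.
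\item Suppose the boards are odd. If $\min\{n(p),n(q)\}\le k$, the game \emph{stops}. Otherwise both labels are answered. F answers first if $n(p)\le n(q)$, and S answers first if $n(p)>n(q)$.
\end{enumerate}
When the game stops, S wins if and only if either $q\notin\Win$, or else $p,q\in\Win$ and $v_k(p)\le v_k(q)$, where
\[
v_k(p)=\begin{cases}
(0,\psi_k(p))&\text{if $p$ is terminal,}\\
(1)&\text{if $p$ is even and not terminal,}\\
([p]_{k-1},\,n(p),\,[p\cat0]_k,\dots,[p\cat k]_k)&\text{if $p$ is odd and $n(p)\le k$,}\\
([p]_{k-1},\,k+1)&\text{if $p$ is odd and $n(p)>k$.}
\end{cases}
\]
We write $p\preceq_k q$ if S has a winning strategy in $H_k(p,q)$. The entries $[p]_j$ are compared by $\preceq_j$.
\end{dfn}

Labels are positive, so $H_0$ never stops at odd boards. Let $u_k(p)$ be the number of labels $\le k$ that have not been answered on $p$, and let the \emph{rank} of $H_k(p,q)$ be the pair $(k,\max\{u_k(p),u_k(q)\})$. The winning condition refers only to games of lexicographically smaller rank, so the definition is a legitimate recursion.

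\begin{lem}\label{Hdet}
Each $H_k(p,q)$ is determined, and the relation ``$p\preceq_kq$'' in the three variables $k,p,q$ is in $\Lam$ in the codes.
\end{lem}

\begin{proof}
We unwind the recursion into one game. If both boards are terminal at a stop, the winning condition is projective, and we evaluate it at once. At any other stop it is a finite Boolean combination of assertions $r\in\Win$ and of assertions $r\preceq_js$ of smaller rank. Put it in conjunctive normal form, let F choose a clause, and let S choose a literal in that clause. The players continue with the game for that literal, exchanging roles if it is negated. There are only finitely many such restarts in a run. The resulting family is projective, with a code for $(k,p,q)$ as its parameter.

Suppose that a position of this game is admissible with the parameter, has length $\alpha$, and has no terminal proper initial segment. The last restart occurred before $\alpha$, and every board still in use has been extended at each step since. Such a board describes a position of length $\alpha$ in some $G_z$ that is admissible with $z$. So all boards in use are terminal, and the game ends without further moves. Thus the family is short. By induction on rank, using Lemma~\ref{closure}, the winner of the unwound game wins $H_k(p,q)$.
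\end{proof}

If a player follows a winning strategy in $H_k$, then that player wins $H_k$ from every pair of boards reached. We use this without comment.

\begin{lem}\label{order}\leavevmode
\begin{enumerate}
\item If $q\notin\Win$ then $p\preceq_kq$. If $p\preceq_kq$ and $q\in\Win$, then $p\in\Win$.
\item If $k>0$ and $p\preceq_kq$, then $p\preceq_{k-1}q$.
\item $\preceq_k$ is a total preorder on the boards of each parity.
\end{enumerate}
\end{lem}

\begin{proof}
We use induction on rank. For (1), if $q\notin\Win$ then S follows a winning strategy for II on $q$. If $q\in\Win$ and $p\notin\Win$, then F follows a winning strategy for I on $q$ and one for II on $p$.

For (2), S follows her strategy for $H_k$ until $H_k$ stops. This happens no later than $H_{k-1}$ stops. At that point $p\preceq_{k-1}q$, by (1) and the definition of $v_k$, so she can switch to a winning strategy for $H_{k-1}$.

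For totality, suppose that F wins $H_k(q,p)$. His strategy plays labels on $p$ and answers on $q$. It sees the answer on $p$ first only if $n(p)<n(q)$, and then S also sees that answer first in $H_k(p,q)$. So S can use this strategy in $H_k(p,q)$. At the stop, $p\in\Win$, and either $q\notin\Win$ or $v_k(p)<v_k(q)$. Thus she wins. This also gives reflexivity.

For transitivity, let $p\preceq_kq\preceq_kr$. S composes her two strategies, keeping $q$ as an auxiliary board. Labels pass from $r$ to $q$ to $p$, and answers pass the other way. The answer on $r$ depends on the answer on $p$ only if $n(p)\le n(q)\le n(r)$. Hence the composition respects the order of moves in $H_k(p,r)$. She continues until one of the three games stops. It suffices to show that $p\preceq_kr$ at that point.

By (1) we may assume that all three boards are in $\Win$. Then $v_k(p)\le v_k(q)\le v_k(r)$, where we use (2) for an odd pair whose game has not stopped. If $H_k(p,r)$ has stopped, we are done. Otherwise $q$ caused the stop, so $v_k(p)\neq v_k(q)$ and $v_k(p)<v_k(r)$. This is possible only if the boards are odd and $r\not\preceq_{k-1}p$. Then $p\preceq_kr$ by (2) and totality.
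\end{proof}

We write $p\prec_kq$ for $q\not\preceq_kp$, and $\equiv_k$ for the associated equivalence relation. By (2), $p\prec_jq$ implies $p\prec_kq$ for $j\le k$.

\subsection{Chains of boards}

A \emph{chain} is a sequence $\langle p_i\mid i<\omega\rangle$ of boards in $\Win$ of the same parity, together with a nondecreasing sequence of \emph{grades} $g_i\in\omega$, such that
\[
p_{i+1}\prec_jp_i\ \text{ if }g_i=2j,\qquad p_{i+1}\preceq_jp_i\ \text{ if }g_i=2j+1 .
\]
The pair $(p_i,p_{i+1})$ is \emph{link $i$}, and $j$ is its \emph{level}. We equip the link with a winning strategy, for F in $H_j(p_i,p_{i+1})$ if $g_i$ is even, and for S in $H_j(p_{i+1},p_i)$ if $g_i$ is odd. The link is \emph{stopped} if this game has stopped.

In both cases the strategy produces the label on $p_{i+1}$, given the label on $p_i$, and it produces the answer on $p_i$. For the latter it needs the answer on $p_{i+1}$ only if $n(p_{i+1})\le n(p_i)$. If $g_i$ is even, it needs that answer only if $n(p_{i+1})<n(p_i)$.

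We now describe how to \emph{run} a chain. Fix a winning strategy for I from $p_0$. Boards may be deleted along the way, but $p_0$ never is. We will maintain the following.
\begin{itemize}
\item[$(\dagger)$] The boards, grades and strategies of links $0,\dots,i$ are replaced only at moments when $(g_0,\dots,g_i)$ decreases lexicographically.
\end{itemize}

\emph{Even boards.} If some $p_i$ is terminal, then so are all later boards, by the definition of $v_j$. In this case the run \emph{ends}. Otherwise I's strategy gives a label on $p_0$, and the links give the labels on $p_1,p_2,\dots$ in turn.

\emph{Odd boards.} First we \emph{prune} the chain. For $i=0,1,\dots$ in turn, ask whether there are $j$ and $i'>i$ with $2j<g_i$ and $p_{i'}\prec_jp_i$. If so, take the least such $j$ and an $i'$ for it. Delete the boards strictly between $p_i$ and $p_{i'}$, renumber, and give the new link $i$ the grade $2j$. This respects $(\dagger)$. The grades remain nondecreasing. For if link $i+1$ were lowered to $2j<g_i$, then some later board would be $\prec_j p_{i+1}\preceq_jp_i$, and link $i$ would already have been lowered to at most $2j$.

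After pruning, the following holds.
\begin{itemize}
\item[$(\ddagger)$] If link $i$ is stopped and has level $j$, then $p_{i+1}\equiv_{j-1}p_i$, $n(p_{i+1})\le n(p_i)$, and link $i+1$ is stopped.
\end{itemize}
Indeed, the equivalence holds because of the pruning. Then $v_j(p_{i+1})\le v_j(p_i)$ gives $n(p_{i+1})\le\min\{n(p_i),j\}$, and link $i+1$ has level at least $j$.

Call the step \emph{visible with label $n$} if $n(p_i)=n$ for all large $i$. If the step is not visible, then no link is stopped, by $(\ddagger)$. Moreover $n(p_{i+1})>n(p_i)$ for infinitely many $i$. For these $i$, link $i$ produces the answer on $p_i$ outright, and the remaining answers are obtained by working downward from them. At visible steps we will supply the answers separately in each application.

\emph{Limits.} By $(\dagger)$, each link is replaced only finitely often. We take the eventual links. Their strategies have been followed on a final segment of the run, so the required relations hold between the limit boards. These boards are in $\Win$, by the strategy on $p_0$ and Lemma~\ref{order}(1). Thus we have a chain again.

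The board $p_0$ becomes terminal at some countable stage if play continues, so the run ends.

\begin{lem}\label{wf}
Each $\prec_k$ is wellfounded on $\Win$.
\end{lem}

\begin{proof}
Otherwise let $u$ be least such that there is an infinite $\prec_k$-descending sequence of boards $p\in\Win$ with $u_k(p)\le u$. Run it as a chain with all grades $2k$. The grades stay even and at most $2k$.

At a visible step with no stopped link, the links produce the answers. This is because their grades are even and the labels are eventually equal. Suppose instead that some link is stopped. By $(\ddagger)$, all sufficiently late links are stopped, have the same level $j\le k$ and the same label $n\le j$, and satisfy $p_{i+1}\equiv_{j-1}p_i$. So the tuples $([p_i\cat0]_j,\dots,[p_i\cat j]_j)$ are eventually strictly decreasing. But $u_k(p_i\cat b)<u$, and ${\prec_j}\subseteq{\prec_k}$, so this contradicts the minimality of $u$.

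Hence the run continues until it ends. Then the tuples of ordinals $\psi_k(p_i)$ are eventually strictly decreasing, which is absurd.
\end{proof}

\subsection{The limit property}

We identify $z$ with the initial board of $G_z^*$, so that $z\in A$ if and only if $z\in\Win$.

\begin{lem}\label{limit}
Suppose that $z_i\in A$ and $z_{i+1}\equiv_iz_i$ for all $i$, and that $z_i\to z$. Then $z\in A$.
\end{lem}

\begin{proof}
Otherwise II has a winning strategy $\tau$ in $G_z^*$. Run the chain $p_i=z_i$ with grades $g_i=2i+1$. We will maintain that
\begin{equation}\label{infty}
g_i\to\infty .
\end{equation}
By Lemma~\ref{wf}, no even grade can occur infinitely often in a chain. So \eqref{infty} says that each odd grade occurs only finitely often. Pruning creates no odd grades, and therefore preserves \eqref{infty}.

We also build a sequence $q$, which receives one label and one answer at each visible step. No label is visible twice, since almost all surviving boards would then contain it twice.

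Consider a visible step with label $n$. Let $b=\tau(q\cat n)$ if $q\cat n$ is a legal position of $G_z^*$ consistent with $\tau$, and let $b=0$ otherwise. Append $n,b$ to $q$. By \eqref{infty} and Lemma~\ref{wf}, for each $j$ the classes $[p_i]_j$ are eventually constant. If $j\ge\max\{n,b\}$, the definition of $v_j$ shows that $[p_i\cat b]_j$ is eventually constant too. So there is a nondecreasing function $j\mapsto i(j)$ such that
\[
p_{i+1}\cat b\preceq_jp_i\cat b\quad\text{for all }i\ge i(j).
\]
Choose $m\ge i(n-1)$ such that $g_m>2n-1$ and $n(p_i)=n$ for all $i\ge m$. We proceed as follows.
\begin{itemize}
\item For $i\ge m$, answer $b$ on $p_i$. Give link $i$ the largest grade $2j+1$ such that $2j+1<g_i$ and $i(j)\le i$. These grades are at least $2n-1$, are nondecreasing, and tend to infinity.
\item For $i<m$, lower the grade of link $i$ to $2n-1$ if it was larger. None of these links is now stopped. Indeed, a link that was stopped before has both labels $\ge n$ by $(\ddagger)$, and its level is now below $n$. So these links produce the answers on $p_{m-1},\dots,p_0$ in turn.
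\end{itemize}
We obtain a chain, and $(\dagger)$ and \eqref{infty} are preserved.

To see \eqref{infty} at a limit, note that a link can acquire the grade $2j+1$ only at a visible step with label at most $j+1$. There are finitely many such steps. After the last of them, or from the start if there is none, only finitely many links have that grade, and no new ones appear.

Now consider the boards at the end of the run. Their parameters form a subsequence of $\langle z_i\rangle$. Almost all of them are terminal and won by I. By \eqref{infty}, each $\psi_j(p_i)$ is eventually nonincreasing in $i$, and hence eventually constant.

We claim that $c(p_i)\to c(q)$. If step $\xi$ is visible with label $n$, then almost all $p_i$ have the label $n$ at step $\xi$, with the same answer as in $q$. Conversely, suppose that the eventual value of $t_n(p_i)$ is $1+\xi$. Then infinitely many boards had the label $n$ at step $\xi$. By \eqref{infty} some link was stopped, so by $(\ddagger)$ the step was visible, and its label was $n$. This proves the claim.

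Since $\langle\theta_j\rangle$ is a scale, $(z,c(q))\in Y$. So $q$ is a legal run of $G_z^*$ won by I. By construction it follows $\tau$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{suslin}]
Let $B\in\Lam$ code $A$ and the relations $\preceq_k$ on $A$. For $z\in A$, let $\varphi_k(z)$ be the rank of $z$ in the prewellorder $\preceq_k$ of $A$. The tree
\[
\{(z\uh m,\langle\varphi_k(z)\mid k<m\rangle)\mid z\in A,\ m<\omega\}
\]
belongs to $L(B,\R)$. By Lemma~\ref{limit} it projects to $A$.
\end{proof}

\section{Models of $\AD^+$ from long game determinacy}\label{sec:ad}

Our aim here is the following theorem.

\begin{thm}\label{adplus}
For every $A\in\Lam$ there is an inner model of $\mathsf{ZF}+\AD^+$ containing all reals in which $A$ is Suslin and co-Suslin.
\end{thm}

We regard the levels $L_\alpha(A,\R)$ as structures with a predicate for $A$. The next lemma is a relativization of the argument of \cite{MS08}.

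\begin{lem}\label{sigma1}
For every $A\in\Lam$ and every formula $\varphi$, the set of all $z$ such that $L_\alpha(A,\R)\models\varphi[z]$ for some limit ordinal $\alpha$ belongs to $\Lam$.
\end{lem}

\begin{proof}
Consider the following game of length $\omega$. The players alternate reals, forming a countable set $\sigma$. With each move, I also plays one digit of a code for a relation $e$ on $\omega$. He wins if, for some limit $\beta$, the structure $(\omega,e)$ is isomorphic to $L_\beta(A\cap\sigma,\sigma)$, and this model has exactly the reals $\sigma$, contains $z$, and satisfies $\varphi[z]$. The payoff is in $\Lam$. By Lemma~\ref{closure}, it suffices to show that I wins exactly when $z$ is in our set.

If $L_\alpha(A,\R)\models\varphi[z]$, then I wins by bookkeeping. He builds a countable elementary substructure containing $z$ and II's moves, and he enumerates its reals and its membership relation as he goes.

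Conversely, let $\tau$ be a winning strategy for I. Take a countable $X\prec H_\theta$ with $\tau,A,z\in X$, where $\theta$ is large and regular. Let $M$ be its transitive collapse, and let II play an $M$-generic enumeration $g$ of $\R\cap X$ against $\tau$. Then $\sigma=\R\cap X$, and the run is in $M[g]$. Hence $\beta\in M$, and $L_\beta(A\cap\sigma,\sigma)$ is a level of the collapse of $L(A,\R)$. By elementarity, $z$ is in our set.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{adplus}]
By Theorem~\ref{suslin}, it suffices to show that $L(A,\R)\models\AD^+$ for every $A\in\Lam$.

Suppose that $\AD$ fails there, and let $\alpha$ be the least limit ordinal such that $L_\alpha(A,\R)$ contains an undetermined set. By minimizing ordinal parameters, we find one that is definable over $L_\alpha(A,\R)$ from a real. By Lemma~\ref{sigma1} this set is in $\Lam$, so it is determined, a contradiction. Thus $L(A,\R)\models\AD$ for every $A\in\Lam$. These models satisfy $\mathsf{DC}$, since $V$ satisfies choice.

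Now consider the relation ``$y$ is not ordinal definable from $A$ and $x$ in $L(A,\R)$.'' It is in $\Lam$ by Lemma~\ref{sigma1}, and it is total by $\AD$. It has no uniformization in $L(A,\R)$, because every set there is ordinal definable from $A$ and a real. By Theorem~\ref{suslin}, it has one in $L(B,\R)$ for some $B\in\Lam$. So $B\notin L(A,\R)$.

By Wadge's lemma in $L(A\oplus B,\R)$, every set of reals in $L(A,\R)$ is Wadge reducible to $B$. By Theorem~\ref{suslin} again, all these sets are Suslin in some $L(B',\R)\models\AD$ containing $A$. Finally, an inner model of $\AD$ containing $\R$ satisfies $\AD^+$ if all its sets of reals are Suslin in a larger model of $\AD$. This is due to Woodin; see \cite[Section 2.1]{Sa13}.
\end{proof}

\section{The length of a comparison}\label{sec:length}

This section uses no determinacy hypothesis in $V$. Fix $n\geq1$ and a real $x$. Premice are Mitchell--Steel premice over $x$, as in \cite{MS94,St10}. We write $M|\gamma$ for the initial segment of $M$ of height $\gamma$, $M\|\gamma$ for its passive version, and $\hgt(M)$ for the height of $M$. A \emph{measure} is an extender of type I, which we identify with its normal measure. A set $Z\subseteq\delta$ is a \emph{witness against $\delta$} if no $\kappa<\delta$ is $Z$-strong up to $\delta$, as witnessed by extenders belonging to $M\|\delta$. Thus $\delta$ is Woodin in $M$ when $M$ contains no such witness.

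Call a premouse \emph{low} if none of its initial segments, including itself, is $n$-large. Cores and iterates of low premice are low.

\begin{dfn}
Let $P$ be a countable passive premouse of height $\eta$. A \emph{Q-structure for $P$} is a countable, sound, low premouse $Q$ properly extending $P$ such that $\rho_\omega(Q)=\eta$, $\eta$ is Woodin in $Q$, and some witness against $\eta$ is definable over $Q$. We let $Z(Q)$ be the first such witness in the order of constructibility.
\end{dfn}

The goal of the section is the following.

\begin{thm}\label{dispute}
There is a short projective family of games $D(Q^0,Q^1)$, indexed by codes for pairs of distinct Q-structures for the same premouse, with the following property. Let $W$ be an inner model of $\AD$ containing $\R$. If $Q^0$ is iterable in $W$, then I wins $D(Q^0,Q^1)$. If $Q^1$ is iterable in $W$, then II wins $D(Q^0,Q^1)$.
\end{thm}

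\subsection{Coiterations of low premice}

\begin{lem}\label{low}
Let $M$ be low, and let $E$ be an extender on its sequence, possibly the top extender. Put $\kappa=\crit(E)$ and $K=M\|\lh(E)$.
\begin{enumerate}
\item If $\kappa$ is a limit of Woodin cardinals of $K$, then $E$ is a measure.
\item $K$ has no Woodin cardinal $\delta\ge\kappa$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $M|\lh(E)$ is not $n$-large, $\Phi_n$ fails in $K|\kappa$. Let $K'=\ult(K,E)$.

Suppose that (1) fails. By the initial segment condition, the normal measure $U$ derived from $E$ belongs to $K$, and hence to $K'$. Let $k\colon\ult(K,U)\to K'$ be the factor map, and let $X\in\ult(K,U)$ be a subset of $\wp(\kappa)$. Then $k(X)=X$. Also $X\in\ult(K',U)$, because $K$ and $K'$ have the same subsets of $\kappa$. By elementarity of $k$, the model $\ult(K,U)$ has a normal measure on $\kappa$ whose ultrapower contains $X$. So $o(\kappa)=\kappa^{++}$ in $\ult(K,U)$. As $i_U(\kappa)$ is a limit of Woodin cardinals there, $\Phi_n$ holds below $i_U(\kappa)$. Thus it holds in $K|\kappa$, a contradiction.

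Suppose that $\delta\ge\kappa$ is Woodin in $K$. Then $\delta$ is Woodin in $K'$ and $\delta<i_E(\kappa)$, so $\kappa$ is a limit of Woodin cardinals. By (1), $\kappa^+$ is the largest cardinal of $K$, and so $\delta=\kappa$. Then $K|\kappa$ has a limit of Woodin cardinals $\bar\kappa$ that is $(\bar\kappa+2)$-strong. The factor map argument above gives $o(\bar\kappa)=\bar\kappa^{++}$. Again $\Phi_n$ holds in $K|\kappa$, a contradiction.
\end{proof}

Fix distinct Q-structures $Q^0,Q^1$ for $P$, and let $\eta=\hgt(P)$. Neither is an initial segment of the other. A \emph{coiteration} is a pair $(\cT^0,\cT^1)$ of padded $\omega$-maximal trees on $Q^0,Q^1$, formed by iterating away least disagreements. At limit stages we allow arbitrary cofinal wellfounded branches. We write $M^e_\alpha$ and $j^e_{\alpha,\beta}$ for the models and maps of $\cT^e$. Let $\gamma_\alpha$ be the index of the least disagreement at stage $\alpha$, and put
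\[
K_\alpha=M^0_\alpha\|\gamma_\alpha=M^1_\alpha\|\gamma_\alpha .
\]
For $\alpha<\beta$, the ordinal $\gamma_\alpha$ is a cardinal of $K_\beta$, and $K_\beta\|\gamma_\alpha=K_\alpha$.

For a limit $\mu$, let $\delta_\mu=\sup_{\alpha<\mu}\gamma_\alpha$. This is not the index of an extender, so $\delta_\mu<\gamma_\mu$. Call $\mu$ \emph{contested} if $\delta_\mu$ is Woodin in $K_\mu$. We also count $0$ as contested, with $\delta_0=\eta$.

\begin{lem}\label{coit}\leavevmode
\begin{enumerate}
\item If $\mu$ is contested, then every extender used at a stage $\ge\mu$ has critical point above $\delta_\mu$. Hence, in both trees, $\mu$ lies on the branch to every later node.
\item No coiteration terminates. That is, $\gamma_\alpha$ exists at every stage.
\item Given a coiteration of limit length $\mu$ and a cofinal wellfounded branch of $\cT^0$, at most one cofinal wellfounded branch of $\cT^1$ makes $\mu$ uncontested.
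\end{enumerate}
\end{lem}

\begin{proof}
For (1), note that $\delta_\mu$ is Woodin in $K_\beta$ for all $\beta\ge\mu$, and apply Lemma~\ref{low}(2).

For (2), suppose that a coiteration terminates at $\alpha$. By the proof of the comparison lemma \cite[Theorem 3.11]{St10}, on one side, say side $0$, the main branch drops in neither model nor degree, and $M^0_\alpha\trianglelefteq M^1_\alpha$. By (1), all critical points exceed $\eta=\rho_\omega(Q^e)$, so every branch that uses an extender drops. Hence $\cT^0$ is trivial, $\cT^1$ is not, and $M^1_\alpha$ is unsound. So $Q^0$ is a proper initial segment of $M^1_\alpha$. Since $Q^0$ projects to $\eta$, this collapses $\gamma_0$, which is a cardinal of $M^1_\alpha$. This is a contradiction.

For (3), suppose that there are two such branches. Then $\cT^1$ uses extenders cofinally often, so $\delta(\cT^1)=\delta_\mu$. The first witness $Z$ against $\delta_\mu$ in $M^0_\mu$ belongs to both branch models. But if $Z\subseteq\delta(\cT^1)$ belongs to the models of two distinct cofinal branches, then some $\kappa$ is $Z$-strong up to $\delta(\cT^1)$, by the Martin--Steel uniqueness theorem \cite[Theorem 6.10]{St10}.
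\end{proof}

\subsection{The game}

We first describe a game $D^*(Q^0,Q^1)$ with no bound on its length. Player I is responsible for side $0$, and II for side $1$. Before round $\xi$ the players have built a coiteration of length $\mu_\xi+1$, starting with $\mu_0=0$.

In round $\xi$, Player I plays a real coding a countable extension of this coiteration, including all its models and maps. All new limit stages must be uncontested. The extension must be \emph{blocked} in one of two ways:
\begin{enumerate}
\item[(a)] it has a last stage, and the next ultrapower on side $1$ is illfounded; or
\item[(b)] it has limit length $\theta$, and I also plays a cofinal wellfounded branch of $\cT^0$ for which no cofinal wellfounded branch of $\cT^1$ makes $\theta$ uncontested.
\end{enumerate}
Player II then picks a limit $\mu>\mu_\xi$ for which I has given a branch on side $0$. She also picks a cofinal wellfounded branch of $\cT^1\uh\mu$ that makes $\mu$ contested. The coiteration is cut at $\mu$ and given these two branches, and $\mu_{\xi+1}=\mu$. A player who does not make a legal move loses.

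For limit $\xi$, let $\mu_\xi=\sup_{\zeta<\xi}\mu_\zeta$. By Lemma~\ref{coit}(1), each tree has exactly one cofinal branch. If the branch on side $0$ has no wellfounded limit model, I loses. Otherwise, if the branch on side $1$ has none, II loses. If both limit models are wellfounded, play continues. All these rules are projective.

\begin{lem}\label{honest}
Let $W$ be an inner model of $\AD$ containing $\R$. If $Q^0$ is iterable in $W$, then I can play $D^*(Q^0,Q^1)$ without ever losing. If $Q^1$ is iterable in $W$, then II can.
\end{lem}

\begin{proof}
Let $\Sigma\in W$ be a strategy for $Q^0$. Player I keeps $\cT^0$ according to $\Sigma$. In each round he extends the coiteration for as long as possible. At limits he uses $\Sigma$ on side $0$, and on side $1$ he uses the unique branch that makes the stage uncontested. This construction takes place in $W$.

It cannot last $\omega_1$ steps. Otherwise both trees would have cofinal branches, since $\omega_1$ is measurable in $W$, and the reflection argument of the comparison lemma would give a contradiction. By Lemma~\ref{coit}(2), the construction therefore stops with a blocked extension. At a limit round, the unique cofinal branch of $\cT^0$ is the one chosen by $\Sigma$.

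Now let $\Sigma$ be a strategy for $Q^1$. Player II keeps $\cT^1$ according to $\Sigma$. Given I's extension, let $\mu$ be the first limit stage at which its branch on side $1$ deviates from $\Sigma$. If there is none, then the extension is of type (b), and we let $\mu=\theta$. The branch $\Sigma(\cT^1\uh\mu)$ makes $\mu$ contested, by Lemma~\ref{coit}(3) in the first case and by (b) in the second. She plays this branch. Limit rounds are handled as before.
\end{proof}

\subsection{Reaching an admissible}

The following lemma explains the role of $o(\kappa)=\kappa^{++}$.

\begin{lem}\label{key}
Let $z$ code $(Q^0,Q^1)$, and let $p$ be a legal position of $D^*(Q^0,Q^1)$ of length $\lambda$ with $(z,p)$ admissible. Suppose that both limit models are wellfounded. Then $\mu_\lambda=\delta_\lambda=\lambda$, and $\lambda$ is a limit of Woodin cardinals of $K_\lambda$. Moreover, the indices of the total measures on $\lambda$ on the sequence of $K_\lambda$ are cofinal in $(\lambda^{++})^{K_\lambda}$.
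\end{lem}

Here $(\lambda^{++})^{K_\lambda}$ means $\gamma_\lambda$ if $\lambda^+$ is the largest cardinal of $K_\lambda$.

\begin{proof}
Let $\mathfrak A=L_\lambda[z,p]$. The moves code wellfounded structures, and $\mathfrak A$ contains their transitive collapses. So the coiteration built before round $\xi$ is an element of $\mathfrak A$ for each $\xi<\lambda$, and it is a $\Sigma_1$ function of $\xi$ over $\mathfrak A$. It follows that $\mu_\lambda=\delta_\lambda=\lambda$. The ordinals $\delta_{\mu_{\xi+1}}$ are Woodin in all later models $K_\alpha$, and they are cofinal in $\lambda$.

Write $N^e=M^e_\lambda$, $K=K_\lambda$, and $\pi^e_\alpha=j^e_{\alpha,\lambda}$. Both $N^e$ have height above $\lambda$. So neither belongs to $\mathfrak A$, both trees use extenders cofinally often, and $\lambda$ is a cardinal of both models. By Lemma~\ref{low}, an extender of $N^e$ indexed above $\lambda$ is a measure on $\lambda$ or has critical point above $\lambda$. In particular, if $N^e$ is of type III, then its squash contains $N^e\|\lambda^{++}$. This covers all the objects that we will pull back along $\pi^e_\alpha$.

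Fix $\alpha_0=\mu_{\xi_0}$ beyond the drops on both branches and such that $\lambda=\pi^e_{\alpha_0}(\kappa^e)$ for some $\kappa^0,\kappa^1$. Let $C$ be the set of limit ordinals $\alpha\in(\alpha_0,\lambda)$ such that
\[
\alpha=\mu_\alpha=\delta_\alpha=j^0_{\alpha_0,\alpha}(\kappa^0)=j^1_{\alpha_0,\alpha}(\kappa^1).
\]
This set is closed and $\Delta_1$ over $\mathfrak A$. It is also unbounded. Indeed, let $\beta=\mu_\xi\geq\alpha_0$ and $\zeta<j^e_{\alpha_0,\beta}(\kappa^e)$. Then $\pi^e_\beta(\zeta)<\lambda$. So there is a later $\beta'=\mu_{\xi'}$ with $j^e_{\beta,\beta'}(\zeta)<\delta_{\beta'}$, and after $\beta'$ this ordinal never moves. By $\Sigma_1$ collection we can close off under finding such $\beta'$, and under $\xi\mapsto\delta_{\mu_\xi}$, in $\omega$ steps below $\lambda$. The closure point is in $C$.

For $\alpha\in C$, both maps $\pi^e_\alpha$ have critical point $\alpha$ and send $\alpha$ to $\lambda$.

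\begin{claim}\label{c1}
Let $\alpha\in C$. For both $e$, the extender $F^e_\alpha$ indexed at $\gamma_\alpha$ in $M^e_\alpha$ is a total measure on $\alpha$. For $A\in\wp(\alpha)\cap M^e_\alpha$, we have $A\in F^e_\alpha$ if and only if $\alpha\in\pi^e_\alpha(A)$.
\end{claim}

\begin{proof}
Let $F$ be the first extender used after $\alpha$ on the branch to $\lambda$ in $\cT^e$. It has critical point $\alpha$ and is total over $M^e_\alpha$. Its index is $\gamma_\beta$ for some $\beta\ge\alpha$. Since $\alpha$ is a limit of Woodin cardinals of $K_\beta$, Lemma~\ref{low}(1) shows that $F$ is a measure. So $\alpha^+$ is the largest cardinal of $K_\beta$.

By Lemma~\ref{low}(2), an extender indexed at $\gamma_\alpha$ has critical point at least $\alpha$. Thus $(\alpha^+)^{K_\alpha}<\gamma_\alpha$. If $\beta>\alpha$, then $\gamma_\alpha$ would be a cardinal of $K_\beta$ above $\alpha^+$. Hence $\beta=\alpha$ and $F=F^e_\alpha$. The last assertion holds because the later critical points on the branch exceed $\alpha$.
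\end{proof}

In particular, for $\alpha\in C$ the models $M^0_\alpha$ and $M^1_\alpha$ have the same $\alpha^+$ and agree below it.

\begin{claim}\label{c2}
$N^0$ and $N^1$ have the same subsets of $\lambda$.
\end{claim}

\begin{proof}
By symmetry, it is enough to consider $A\in\wp(\lambda)\cap N^0$. On a final segment of $C$ we have $A=\pi^0_\beta(A\cap\beta)$, and so $A\cap\beta\in M^1_\beta$. Work on this final segment, and put $g(\beta)=\pi^1_\beta(A\cap\beta)$.

If $\alpha$ is a limit point, then $A\cap\alpha=j^1_{\beta,\alpha}(A\cap\beta)$ for all large $\beta\in C\cap\alpha$. Thus $g(\beta)=g(\alpha)$ for these $\beta$.

Let $\beta'$ denote the successor of $\beta$ in $C$. The set of $\beta$ with $g(\beta)\neq g(\beta')$ is $\Delta_1$ over $\mathfrak A$, since the condition says that $j^1_{\beta,\beta'}(A\cap\beta)\neq j^0_{\beta,\beta'}(A\cap\beta)$. If this set were infinite, the supremum of its first $\omega$ elements would be below $\lambda$ by admissibility. This contradicts the previous paragraph. So $g$ is eventually constant. Its eventual value is in $N^1$ and agrees with $A$ below every large $\beta$.
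\end{proof}

Let $\alpha\le\lambda$ be a limit point of $C$. Call an object \emph{stable at $\alpha$} if it has the same preimage under $j^0_{\beta,\alpha}$ and $j^1_{\beta,\alpha}$ for all large $\beta\in C\cap\alpha$. By the two claims, every subset $A$ of $\alpha$ in either model is stable, with preimage $A\cap\beta$. By coding, so is every ordinal below $\alpha^+$, and so is every initial segment of either model of height below $\alpha^+$. Applying this at $\lambda$, we see that $N^0$ and $N^1$ agree below their common $\lambda^+$. Since $\lambda^+$ is a cardinal of both, $\gamma_\lambda>\lambda^+$.

\begin{claim}\label{c3}
Let $X\in K$ be a subset of $\lambda^+$, and let $X^e_\alpha$ be its preimage under $\pi^e_\alpha$, for large $\alpha\in C$. Then $X^0_\alpha=X^1_\alpha$ for unboundedly many $\alpha\in C$.
\end{claim}

\begin{proof}
Let $\beta\in C$ be large and let $\zeta<(\beta^+)^{M^0_\beta}$. Since $\pi^0_\beta(\zeta)$ is stable at $\lambda$, there is $\beta'\in C$ above $\beta$ such that
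\begin{equation}\label{agree}
j^0_{\beta,\beta'}(\zeta)\in X^0_{\beta'}\iff j^0_{\beta,\beta'}(\zeta)\in X^1_{\beta'} .
\end{equation}
This condition is $\Delta_1$ over $\mathfrak A$. By $\Sigma_1$ collection, there are unboundedly many limit points $\alpha$ of $C$ such that, for all these $\beta<\alpha$ and $\zeta$, some such $\beta'$ lies below $\alpha$.

Fix one of these $\alpha$, and let $\zeta^*<\alpha^+$. Choose $\beta\in C\cap\alpha$ from which on the two preimages of $\zeta^*$ coincide, and let $\zeta$ be the preimage at $\beta$. Take $\beta'<\alpha$ satisfying \eqref{agree}. Applying $j^0_{\beta',\alpha}$ to the left side and $j^1_{\beta',\alpha}$ to the right side gives $\zeta^*\in X^0_\alpha\iff\zeta^*\in X^1_\alpha$.
\end{proof}

Now suppose that the conclusion of the lemma fails. Then $K$ has a proper initial segment $R$ with $\rho_\omega(R)=\lambda^+<\hgt(R)$ such that every total measure on $\lambda$ on the sequence of $K$ has index at most $\hgt(R)$. Apply Claim~\ref{c3} to a subset of $\lambda^+$ in $K$ that codes $R$. We obtain an unbounded $C'\subseteq C$ such that, for $\alpha\in C'$, the two preimages of $R$ are one and the same premouse $R_\alpha$. It is a proper initial segment of both $M^e_\alpha$, so $\hgt(R_\alpha)<\gamma_\alpha$.

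For $\alpha\in C'$, let $R^e_\alpha$ be the shortest initial segment of $M^e_\alpha$ that properly extends $R_\alpha$ and is active with a measure on $\alpha$. Call that measure $U^e_\alpha$. By Claim~\ref{c1}, $R^e_\alpha$ exists and has height at most $\gamma_\alpha$. The map $\pi^e_\alpha$ sends it to the shortest initial segment $R^e$ of $N^e$ that properly extends $R$ and is active with a measure $U^e$ on $\lambda$. Here the whole model is understood to be sent to the whole model. For each $\alpha\in C'$ there are two possibilities:
\begin{itemize}
\item both $R^e_\alpha$ have height below $\gamma_\alpha$, and then $U^0_\alpha=U^1_\alpha$;
\item both have height $\gamma_\alpha$, and then $U^e_\alpha=F^e_\alpha$.
\end{itemize}

Let $A\in\wp(\lambda)\cap K$, and take $\alpha\in C'$ so large that $A=\pi^e_\alpha(A\cap\alpha)$ for both $e$. Then $A\in U^e$ if and only if $A\cap\alpha\in U^e_\alpha$. In the first case this condition is independent of $e$. In the second case it is equivalent to $\alpha\in A$ by Claim~\ref{c1}, so again it is independent of $e$. Hence $U^0=U^1$.

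By coherence, $R^e$ is determined by $U^e$ and $K\|\lambda^+$. So $R^0=R^1$ is a common initial segment of $N^0$ and $N^1$, and it has height below $\gamma_\lambda$. This puts a total measure on $\lambda$ on the sequence of $K$ beyond $R$, contrary to the choice of $R$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{dispute}]
In the situation of Lemma~\ref{key}, the players cannot complete $n$ further rounds. For suppose they did, and let $\mu=\mu_{\lambda+n}$. Since $\gamma_\lambda$ is a cardinal of $K_\mu$, the models $K_\mu$ and $K_\lambda$ compute the same $\lambda^{++}$. By Lemma~\ref{key} and coherence, every subset of $\wp(\lambda)$ in $K_\mu$ lies in the ultrapower by a measure on $\lambda$. The $n$ new contested stages provide $n$ Woodin cardinals of $K_\mu$ above $\lambda$. By Lemma~\ref{coit}, there is an extender indexed at $\gamma_\mu$ on one of the sides, and its critical point is above all of them. So that side has an $n$-large initial segment, which is impossible.

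Let $D(Q^0,Q^1)$ be $D^*(Q^0,Q^1)$, cut off at the first position that is admissible with the parameter. At that position, I is declared the winner if he has a winning strategy for the remainder of $D^*$. The remainder is a game on reals with at most $2n$ moves and projective rules. It is therefore determined, and the winning condition is projective. So the family $D$ is short and projective. Every run of $D^*$ ends with a loser, so the theorem follows from Lemma~\ref{honest}.
\end{proof}

\section{A mouse from long game determinacy}\label{sec:mouse}

We now prove Theorem~\ref{main}. We need two standard results.

\begin{thm}[Woodin; see {\cite[Theorem 10.3]{St08b}}]\label{coarse}
Assume $\mathsf{ZF}+\AD^+$. Let $A$ be Suslin and co-Suslin, and let $x\in\R$. Then there are a countable transitive model $N$ of $\mathsf{ZFC}$ containing $x$, a Woodin cardinal $\delta$ of $N$, and trees $T^+,T^-\in N$ such that:
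\begin{enumerate}
\item $N$ has an $(\omega_1,\omega_1)$-iteration strategy for trees based on $V_\delta^N$;
\item for every $N$-generic $G\subseteq\mathrm{Col}(\omega,\delta)$, the reals of $N[G]$ in $p[T^+]$ are exactly those in $A$, and the reals of $N[G]$ in $p[T^-]$ are exactly those outside $A$.
\end{enumerate}
\end{thm}

\begin{thm}[Mitchell--Steel {\cite[Sections 11 and 12]{MS94}}, Steel \cite{St93}]\label{construction}
In the situation of Theorem~\ref{coarse}, let $\langle\mathcal N_\xi\rangle$ be the full background construction over $x$ in $V_\delta^N$.
\begin{enumerate}
\item Each $\mathcal N_\xi$ and each of its cores is iterable, by lifting trees to $N$. Each proper initial segment of $\mathcal N_\xi$ is the core of an earlier level.
\item If all levels are tame, then the construction converges to a premouse $M$ of height $\delta$, whose proper initial segments are cores of levels. For every $Z\subseteq\delta$ in $N$ that is amenable to $M$, some $\kappa<\delta$ is $Z$-strong up to $\delta$ in $M$, as witnessed by total extenders on the sequence of $M$.
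\end{enumerate}
\end{thm}

The last assertion is what the proof of \cite[Theorem 11.3]{MS94} establishes in showing that $\delta$ remains Woodin.

\begin{proof}[Proof of Theorem~\ref{main}]
Fix $x$ and $n$. We may assume that $n\ge1$. Let $A$ be the set of pairs $(u,m)$ such that $u$ codes a countable passive premouse $P$ as a structure on $\omega$, and there is a Q-structure $Q$ for $P$ with the following two properties:
\begin{enumerate}
\item[(i)] I wins $D(Q,Q')$ for all other Q-structures $Q'$ for $P$, whichever codes are used;
\item[(ii)] the element of $P$ denoted by $m$ belongs to $Z(Q)$.
\end{enumerate}
By Theorem~\ref{dispute} and Lemma~\ref{closure}, $A\in\Lam$. By Theorem~\ref{adplus}, there is an inner model $W\supseteq\R$ of $\AD^+$ in which $A$ is Suslin and co-Suslin.

If $Q$ is a Q-structure for $P$ that is iterable in $W$, then by Theorem~\ref{dispute} it is the only one satisfying (i). So for every code $u$ of $P$,
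\begin{equation}\label{capture}
(u,m)\in A\iff m\text{ denotes an element of }Z(Q).
\end{equation}

Apply Theorems~\ref{coarse} and~\ref{construction} in $W$ to $A$ and $x$. If some $\mathcal N_\xi$ is not low, then the first such level is $n$-large. It is iterable in $W$, and hence in $V$, since $W$ contains all reals. In this case we are done.

So suppose that all levels are low. They are tame by Lemma~\ref{low}(2), and we obtain the model $M$. By Theorem~\ref{construction}(2), there is $\kappa<\delta$ that is the critical point of total extenders on the sequence of $M$ with indices unbounded in $\delta$. By Lemma~\ref{low}(2), $M$ has no Woodin cardinal above $\kappa$.

Work in $N$, and let $\theta$ be sufficiently large. Take $X\prec V_\theta^N$ of size less than $\delta$ such that $\delta,M,T^+,T^-\in X$ and $X\cap V_\delta^N=V_\eta^N$ for some cardinal $\eta>\kappa$. Let $\pi\colon\bar N\to X$ invert the transitive collapse, and let $\pi(\bar T^\pm)=T^\pm$. Put $P=M\|\eta$. Then $\pi(\eta)=\delta$ and $\pi(P)=M$.

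\begin{claim}
$\bar N$ contains a witness against $\eta$ that is amenable to $P$.
\end{claim}

\begin{proof}
The ordinal $\eta$ is a cardinal of $M$ and is not Woodin in $M$. Let $Q$ be the shortest initial segment of $M$ of height at least $\eta$ over which a witness against $\eta$ is definable. Any such witness belongs to $M$, so it is amenable to $P$. If $Q=P$, the witness is in $\bar N$.

Otherwise $\eta$ is Woodin in $Q$. Also $\rho_\omega(Q)=\eta$, because a new subset of $\eta$ is definable over $Q$ and $\eta$ is a cardinal of $M$. Thus $Q$ is a Q-structure for $P$, and it is iterable in $W$. We show that $Z(Q)\in\bar N$.

Let $G\subseteq\mathrm{Col}(\omega,\delta)$ be $N$-generic. Since $\bar N$ is countable in $N[G]$, there is an $\bar N$-generic $g\subseteq\mathrm{Col}(\omega,\eta)$ in $N[G]$. By elementarity, $\bar T^+$ and $\bar T^-$ project to complements in $\bar N[g]$. Moreover $\pi$ embeds $\bar T^\pm$ into $T^\pm$. Hence
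\[
p[\bar T^+]\cap\bar N[g]=A\cap\bar N[g].
\]
The premouse $P$ is countable in $\bar N[g]$. So \eqref{capture} defines $Z(Q)$ in $\bar N[g]$ from $P$ and $\bar T^+$. By homogeneity of the collapse, $Z(Q)\in\bar N$.
\end{proof}

On the other hand, apply the elementarity of $\pi$ to Theorem~\ref{construction}(2). For every $Z\subseteq\eta$ in $\bar N$ that is amenable to $P$, some cardinal is $Z$-strong up to $\eta$ in $P$. This contradicts the claim, and completes the proof of Theorem~\ref{main}.
\end{proof}

Corollary~\ref{equiv} follows from Theorems~\ref{Neeman} and~\ref{main}.

\end{document}
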